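\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\la}{\lambda}
\newcommand{\A}{\mathrm A}
\newcommand{\B}{\mathrm B}
\newcommand{\CC}{\mathrm C}
\newcommand{\D}{\mathrm D}
\newcommand{\K}{\mathcal K}
\newcommand{\Sel}{\mathcal S}
\newcommand{\Dv}{\Delta^{(\mathrm v)}}
\newcommand{\De}{\Delta^{(\mathrm e)}}
\newcommand{\dd}[1]{\,\frac{\mathrm d #1}{#1}}

\begin{document}

\title{Elliptic Selberg integrals for the classical Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an elliptic Selberg integral to every weight of every
finite-dimensional irreducible module, or generalised Verma module, of a Lie
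algebra of type $\A_n$, $\B_n$, $\CC_n$ or $\D_n$. We prove that these
integrals are covariant under the Weyl group, and evaluate them as products of
elliptic gamma functions for all weights of multiplicity one. This establishes
an elliptic form of the Mukhin--Varchenko conjecture, with one generic highest
weight, for all classical Lie algebras.
\end{abstract}

\maketitle

\section{Introduction}

Selberg \cite{Selberg} showed in 1944 that, within its domain of convergence,
\[
\int_{[0,1]^k}\prod_{i=1}^k X_i^{\alpha-1}(1-X_i)^{\beta-1}
\prod_{i<j}|X_i-X_j|^{2\gamma}\,\mathrm dX
=\prod_{j=0}^{k-1}
\frac{\Gamma(\alpha+j\gamma)\Gamma(\beta+j\gamma)\Gamma(1+(j+1)\gamma)}
{\Gamma(\alpha+\beta+(k+j-1)\gamma)\Gamma(1+\gamma)}.
\]
Mukhin and Varchenko \cite{MV00} viewed this formula as the $\mathfrak{sl}_2$
case of a general principle: a tensor product multiplicity equal to one should
give an integral that is a product of gamma functions.

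Let $\mathfrak g$ be a simple Lie algebra with simple roots
$\alpha_1,\dots,\alpha_n$, fundamental weights $\omega_i$ and simple
reflections $s_i$. Let $\mu=\sum_i\mu_i\omega_i$ with $\mu_i\in\mathbb R$, and
call the vertex $i$ of the Dynkin diagram \emph{integral} if
$\mu_i\in\mathbb N_0$. Write $V_\mu$ for the quotient of the Verma module with
highest weight vector $v_\mu$ by the relations $f_i^{\mu_i+1}v_\mu=0$ for
integral $i$. This is a generalised Verma module, and it is the
finite-dimensional irreducible module when all vertices are integral. For
$k_1,\dots,k_n\in\mathbb N_0$ put
\[
\la:=\mu-k_1\alpha_1-\dots-k_n\alpha_n .
\]
The master function has $k_i$ variables at the vertex $i$ and is given by
\begin{equation}\label{master}
\Phi=\prod_{i,j}\big(X^{(i)}_j\big)^{\kappa_i-1}
\big(1-X^{(i)}_j\big)^{-\gamma(\mu,\alpha_i)}
\prod_{(i,j)<(i',j')}\big(X^{(i)}_j-X^{(i')}_{j'}\big)^{\gamma(\alpha_i,\alpha_{i'})}.
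\end{equation}
The exponents $\kappa_i$ encode the highest weight of a second module. If this
weight is generic, the relevant multiplicity space of the tensor product is the
weight space $V_\mu[\la]$. The Mukhin--Varchenko conjecture, with an
integration chain allowed as in \cite{TV,Warnaar}, then says that an integral of
$\Phi$ is a product of gamma functions whenever $\dim V_\mu[\la]=1$.

For $\mathfrak g=\A_n$ and $\mu$ a multiple of $\omega_n$, the integral was
evaluated by Tarasov and Varchenko \cite{TV} for $n=2$ and by Warnaar
\cite{Warnaar} for all $n$. Mimachi and Takamuki \cite{MT} treated the vector
representations of the other classical algebras. Related $q$-series for extremal
weights of simply laced algebras occur as vertex functions of zero-dimensional
quiver varieties, see \cite{DJ,DKL,DS}. At the elliptic level, the $\A_1$
integral is due to Spiridonov \cite{Spiridonov} in one variable. In $k$
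variables it was conjectured by van Diejen and Spiridonov \cite{vDS} and proved
by Rains \cite{Rains10}. Albion, Rains and Warnaar \cite{ARW} then obtained the
elliptic analogue of Warnaar's $\A_n$ integral, again for $\mu$ a multiple of
$\omega_n$. In this paper we treat every classical Lie algebra, every $\mu$ and
every weight of multiplicity one.

From now on $0<p,q,t<1$, $c:=(pq/t)^{1/2}$, and $\Gamma$ denotes the elliptic
gamma function
\[
\Gamma(z)=\Gamma_{p,q}(z):=\prod_{i,j\geqslant0}
\frac{1-p^{i+1}q^{j+1}/z}{1-p^iq^jz}.
\]
Parameters are grouped into lists. For lists $U,V$ we write $(U,V)$ for the
concatenation, $UV$ for the list of all products $uv$, and $\Pi U$ for the
product of the entries of $U$. The lists $aU$ and $1/U$ are formed entrywise,
$U^{\pm}:=(U,1/U)$ and $\Gamma(U):=\prod_{u\in U}\Gamma(u)$. Following
\cite{ARW}, the vertex and edge densities in $z=(z_1,\dots,z_k)$ and
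$w=(w_1,\dots,w_\ell)$ are
\begin{align*}
\Dv(z;U)&:=\frac{(p;p)_\infty^k(q;q)_\infty^k}{2^kk!(2\pi\mathrm i)^k}
\prod_{i<j}\frac{\Gamma(tz_i^\pm z_j^\pm)}{\Gamma(z_i^\pm z_j^\pm)}
\prod_{i=1}^k\frac{\Gamma(t)\Gamma(Uz_i^\pm)}{\Gamma(z_i^{\pm2})},\\
\De(z;w;c)&:=\Gamma(cz^\pm w^\pm),
\end{align*}
where $(a;q)_\infty:=\prod_{j\geqslant0}(1-aq^j)$. Our evaluations are built
from the products
\[
P_m(U):=\prod_{j=0}^{m-1}\prod_{r<s}\Gamma(t^ju_ru_s)
\quad\text{and}\quad
P_m(U\,|\,V):=\prod_{j=0}^{m-1}\Gamma(t^jUV).
\]

Let $\mathfrak g$ be of type $\A_n$, $\B_n$ or $\CC_n$ ($n\geqslant2$ in the
last two cases), or $\D_n$ ($n\geqslant3$). In terms of an orthonormal basis,
$\alpha_i=\varepsilon_i-\varepsilon_{i+1}$, except that $\alpha_n$ is
$\varepsilon_n$, $2\varepsilon_n$ and $\varepsilon_{n-1}+\varepsilon_n$ in types
$\B$, $\CC$ and $\D$ respectively. Write $\la=\sum_r\la_r\varepsilon_r$. In type
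$\A$ the $\la_r$ are determined up to a common real constant, which may be
chosen freely. For each $r$ take $a_r\in\mathbb C^\ast$ and form the pair
\[
e_r:=\big(a_r,\,-t^{\la_r}/a_r\big).
\]
The Weyl group acts on $a=(a_r)$ by permutations and inversions. Its joint action
on $(\la,a)$ permutes and inverts the pairs $e_r$ in the same way.

Each vertex has bases $(q_i,t_i)$ and each edge has a parameter $c_{ij}$. These
are $(q,t)$ and $c$, with the following exceptions:
\[
q_n:=q^2\ \text{ in type $\B$},\qquad
t_n:=t^2\ \text{ and }\ c_{n-1,n}:=ct^{-1/2}\ \text{ in type $\CC$}.
\]
The label $i$ in $\Gamma_i$, $\Dv_i$ or $P^{(i)}_m$ means that $(q,t)$ is
replaced by $(q_i,t_i)$. Likewise $c_i:=(pq_i/t_i)^{1/2}$. Let
$h_i:=hc^{i-n}$, where $h=1,\,q^{-1/2},\,t^{1/2},\,c$ in types $\A,\B,\CC,\D$
respectively. If $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$, define the quadruple
\begin{equation}\label{Ti}
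T_i:=(E_i^+,E_i^-),\qquad E_i^+:=t^{1/2}h_ie_i,\qquad
E_i^-:=t^{1/2}/(h_ie_{i+1}).
\end{equation}
For the remaining vertex define
\begin{equation}\label{Tn}
T_n:=\begin{cases}
t^{1/2}\big(q^{-1/2}e_n,\,q^{1/2}e_n\big)&\text{in type $\B$},\\
t\big(t^{-1/2}e_n,\,t^{1/2}e_n\big)&\text{in type $\CC$},\\
t^{1/2}(e_{n-1},e_n)&\text{in type $\D$}.
\end{cases}
\end{equation}
In all cases these lists satisfy the balancing condition
\begin{equation}\label{bal}
\Pi T_i=t_i^{\,2+\langle\la,\alpha_i^\vee\rangle}.
\end{equation}
Finally, for $x_1,\dots,x_n\in\mathbb C^\ast$ let
$S_i:=(pq_it_i^{-\mu_i})^{1/2}x_i^\pm$. The \emph{elliptic Selberg integral of
$\mathfrak g$} is
\begin{equation}\label{I}
I_\mu(\la;a):=\int\prod_{i=1}^n\Dv_i\big(z^{(i)};T_i,S_i\big)
\prod_{\text{edges }ij}\De\big(z^{(i)};z^{(j)};c_{ij}\big)
\dd{z^{(1)}}\cdots\dd{z^{(n)}},
\end{equation}
where $z^{(i)}$ consists of $k_i$ variables. We assume throughout that
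\begin{equation}\label{ass}
pq<t_i\quad\text{and}\quad pq<t_i^{\mu_i}\qquad(1\leqslant i\leqslant n),
\end{equation}
and that no product of two of the $a_r^{\pm1},x_i^{\pm1}$, squares included, is
real, apart from $a_ra_r^{-1}$ and $x_ix_i^{-1}$. All variables then run over a
single star-shaped contour enclosing the lists $T_i$ and $S_i$, see
Section~\ref{S_contours}. In Section~\ref{S_limit} we explain how \eqref{master}
arises from the integrand.

\begin{theorem}[Elliptic Selberg integrals of classical type]\label{T_main}
If $V_\mu[\la]=0$ then $I_\mu(\la;a)=0$. If $\dim V_\mu[\la]=1$ then
$I_\mu(\la;a)$ is a finite product of values of $\Gamma_{p,q}$, and in type $\B$
also of $\Gamma_{p,q^2}$, at monomials in the parameters.

Explicitly, one applies \eqref{weyl} below until
$\langle\la,\alpha_i^\vee\rangle\geqslant0$ for all integral $i$. Each connected
component of $\{i:k_i>0\}$ then contributes one of the products \eqref{D3},
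\eqref{caseA}, \eqref{case1}, \eqref{caseB} or \eqref{caseC}.
\end{theorem}

The second theorem holds in every multiplicity.

\begin{theorem}[Weyl group symmetry]\label{T_weyl}
Let $i$ be an integral vertex such that
$m:=-\langle\la,\alpha_i^\vee\rangle\geqslant0$. Then
\begin{equation}\label{weyl}
I_\mu(\la;a)=P^{(i)}_m(T_i)\,P^{(i)}_{\mu_i}(T_i\,|\,S_i)\,I_\mu(s_i\la;s_ia).
\end{equation}
On the right $k_i$ is replaced by $k_i-m$, and the integral is read as $0$ if
$k_i<m$.
\end{theorem}

For example, let $\mathfrak g=\B_n$, let $\mu=\mu_1\omega_1$ with $\mu_1$ real,
and take $(k_1,\dots,k_n)=(k,2k,\dots,2k)$. The reflections
$s_2,\dots,s_{n-1},s_n,s_{n-1},\dots,s_2$ leave an $\A_1$ integral, and we obtain
\begin{align*}
I_\mu(\la;a)={}&P^{(n)}_{2k}\big((t/q)^{1/2}e_2,(tq)^{1/2}e_2\big)\,
P_k\big(t^{1/2}h_1e_1,t^{1/2}e_2/h_1,S_1\big)\prod_{j=1}^k\Gamma(t^j)\\
&\times\prod_{i=2}^{n-1}P_k\big(t^{1/2}h_ie_2,t^{1/2}/(h_ie_{i+1})\big)\,
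P_k\big(t^{1/2}h_ie_{i+1},t^{1/2}e_2/h_i\big).
\end{align*}
For the lowest weight of any finite-dimensional $V_\mu$, the evaluation has one
factor from \eqref{weyl} for each positive root.

The proof of Theorem~\ref{T_weyl} uses a transformation of van de Bult
\cite{vdB} as a simple reflection. Each application creates new parameters at
the neighbouring vertices. The lists \eqref{Ti} and \eqref{Tn} are designed so
that enough of these cancel for the integrand to keep its form. Reflecting one
vertex at a time is modelled on the reproduction of critical points in
\cite{MV04}, and the bases $q_i,t_i$ are suggested by the screening currents of
\cite{FR}. In type $\A$, chains of this kind are familiar from supersymmetric
gauge theory \cite{HPS}.

For Theorem~\ref{T_main} we combine this symmetry with the
Berenstein--Zelevinsky classification of weights of multiplicity one \cite{BZ}.
All but one of the resulting families can be brought to the $\A_n$ integral of
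\cite{ARW}. The exception sits on the fork of $\D_n$ and is a second elliptic
$\A_3$ Selberg integral. We evaluate it by extending Rains' commutation relation
for the interpolation kernel \cite{Rains18} to unequal dimensions.

We do not treat the exceptional Lie algebras, or the further multiplicity-one
cases that occur for nongeneric $\kappa_i$. As in \cite{ARW}, we do not carry
out the classical limit of the integration contour.

Section~\ref{S_prelim} deals with contours and recalls the $\A_n$ integral.
Section~\ref{S_kernel} contains the commutation relation, and the two theorems
are proved in Section~\ref{S_proofs}.

\section{Elliptic preliminaries}\label{S_prelim}

\subsection{The elliptic gamma function}
The reflection formula $\Gamma(z)\Gamma(pq/z)=1$ implies that two parameters of
$\Dv$ with product $pq$ may be deleted. We say that they \emph{cancel}. In
particular, $S_i$ drops out of \eqref{I} if $\mu_i=0$. For the progression
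$[b]_d:=(b,bt,\dots,bt^{d-1})$, cancellation and $c^2t=pq$ give
\begin{equation}\label{tele}
\Gamma\big(c[b]_d^\pm z^\pm\big)=\Gamma\big(cbz^\pm,\,ct^{1-d}z^\pm/b\big).
\end{equation}
From $\Gamma(z)=\Gamma_{p,q^2}(z,qz)$ and $\Gamma_{p^2,q^2}(z^2)=\Gamma(z,-z)$ we
get $\Gamma_{p,q^2}(z^2)=\Gamma(z,-z,p^{1/2}z,-p^{1/2}z)$. Hence, for single
variables $z$ and $w$,
\begin{equation}\label{quad}
\prod_{y=q^{\pm1/2}w}\Gamma_{p,q^2}\big(q^{1/2}uy^\pm\big)=\Gamma(uw^\pm),\qquad
\Gamma_{p,q^2}(qz^{\pm2})=\Gamma\big(q^{1/2}z^\pm,-q^{1/2}z^\pm\big).
\end{equation}
We also need $\Gamma_{p,q^2}(q)=(q^2;q^2)_\infty/(q;q)_\infty$.

\subsection{Contours}\label{S_contours}
By a \emph{contour} we mean a positively oriented curve
$C=\{\mathrm e^{\rho(\phi)+\mathrm i\phi}\}$, where $\rho$ is real, smooth, odd
and $2\pi$-periodic. Then $C=C^{-1}$, and $sC$ lies inside $C$ for $0<s<1$. Call
a list $U$ \emph{separated} if $uv\notin[1,\infty)$ for all $u,v\in U$, where
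$u=v$ is allowed.

Since $1/\Gamma(z^\pm)$ is holomorphic on $\mathbb C^\ast$, each integrand below
has poles only where $uz^{\pm1}$ or $sz^{\pm1}w^{\pm1}$ lies in
$p^{-\mathbb N_0}q^{-\mathbb N_0}$. Here $z,w$ are integration variables, $u$
belongs to a finite list $U$, and $0<s<1$.

\begin{lemma}\label{L_contour}
If $U$ is separated, some contour $C$ encloses $U$. The integral with all
variables on $C$ is independent of this choice and is locally holomorphic in the
parameters.
\end{lemma}

\begin{proof}
We need $\rho(\arg u)>\log|u|$ for all $u\in U$. For real $u$ this says $|u|<1$,
which holds because $u^2<1$. For $\phi\neq0,\pi$, the conditions at $\phi$ and
$-\phi$ are compatible because $|uv|<1$ whenever $\arg u=-\arg v$. So $\rho$
exists. No pole meets the resulting cycle, and the admissible $\rho$ form a
convex set. The remaining claims follow from Cauchy's theorem and compactness.
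\end{proof}

If $U$ is scaled to $sU$ with $s$ decreasing from $1$ to $0$, the same contour
remains admissible, and eventually so is the unit circle. Our integrals therefore
agree with the usual meromorphic continuations \cite[Section~10]{Rains10}, and
our identities extend to complex parameters in the usual way.

\begin{lemma}\label{L_sep}
The list $\mathcal U(\la,a):=(T_1,S_1,\dots,T_n,S_n)$ is separated. So is its
concatenation with $\mathcal U(s_i\la,s_ia)$, provided that $t<q$ in type $\B$.
\end{lemma}

\begin{proof}
We have $\Pi e_r<0$, and $\Pi S_j<1$ by \eqref{ass}. By the assumption on the
arguments, the only other positive products come from a multiple of $y$ and a
multiple of $1/y$, where $y$ is an entry of some $e_r$. Within
$\mathcal U(\la,a)$ such a product is at most $tc$, except that for $r=n$ the
bound is $t^{1/2}c$ in type $\CC$ and $t$ in type $\D$. If $s_i$ moves $e_r$,
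the largest such product in the concatenation is $t$, except that it is $t/q$
for $i=n$ in type $\B$. In type $\CC$ this uses $c<t^{1/2}$.
\end{proof}

\subsection{The elliptic $\A_n$ Selberg integral}
The following is \cite[Theorem~1.1]{ARW} in rank $m$, with
$U_r=c^{r-m}(t_{2r-1},t_{2r})$ and $V=(t_{2m+1},\dots,t_{2m+4})$ in the notation
used there.

\begin{theorem}[Albion, Rains and Warnaar]\label{T_ARW}
Let $pq<t$, $0=k_0\leqslant k_1\leqslant\dots\leqslant k_m$ and
$d_r:=k_r-k_{r-1}$. Given pairs $U_1,\dots,U_m$ and a quadruple $V$, put
$W_r:=(U_r,tc/U_{r+1})$ for $r<m$ and $W_m:=(U_m,V)$. Suppose that
$(W_1,\dots,W_m)$ is separated and
\begin{equation}\label{balA}
\Pi W_r=t^{2+k_{r-1}+k_{r+1}-2k_r}\quad(r<m),\qquad
\Pi W_m=pq\,t^{2+k_{m-1}-2k_m}.
\end{equation}
Then the integral of
$\prod_{r}\Dv(z^{(r)};W_r)\prod_{r<m}\De(z^{(r)};z^{(r+1)};c)$, with $k_r$
variables in $z^{(r)}$, equals
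\begin{multline*}
\Sel_{k_1,\dots,k_m}(U_1,\dots,U_m;V)\\
:=P_{k_m}(V)\prod_{r=1}^m\bigg(P_{d_r}(U_r)\,P_{d_r}(c^{m-r}U_r\,|\,V)
\prod_{j=1}^{d_r}\Gamma(t^j)\prod_{s=r+1}^mP_{d_r}(tc^{s-r}U_r\,|\,1/U_s)\bigg).
\end{multline*}
\end{theorem}

\subsection{The classical limit of the integrand}\label{S_limit}
This subsection serves as motivation and is not used later. As in
\cite{Rains09}, fix $p$ and let $q\to1$, with $t=q^\gamma$ and $a_r=q^{\nu_r}$.
Let $F(z)$ be the integrand of \eqref{I} as a function of one variable at the
vertex $i$. The ratio $F(q_i^{1/2}z)/F(q_i^{-1/2}z)$ is a quotient of theta
functions $\theta_p(z):=(z;p)_\infty(p/z;p)_\infty$, and it tends to $1$. Put
\[
X:=\theta_p(\eta_iz)^2/\theta_p(-\eta_iz)^2,
\]
where $\eta_i:=\lim h_i$, except that $\eta_n:=1$ in type $\D$. Choose $x_i$ so
that $X=1$ at $z=p^{1/2}x_i$. Expansion to first order, together with
\eqref{bal}, gives
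\[
\frac1{\log q_i}\log\frac{F(q_i^{1/2}z)}{F(q_i^{-1/2}z)}\longrightarrow
z\frac{\partial}{\partial z}\log\Big(\Phi\,z\frac{\mathrm dX}{\mathrm dz}\Big),
\qquad \kappa_i=(\nu,\alpha_i)+\tfrac12\gamma(\alpha_i,\alpha_i).
\]
Thus the $a_r$ carry the $n$ free exponents of \eqref{master}. The minus sign in
$e_r$ keeps the singular points $X=0$ and $X=\infty$ apart.

\section{The interpolation kernel and a commutation relation}\label{S_kernel}

Throughout this section $pq<t$.

\subsection{The elliptic interpolation kernel}
We use the following properties of Rains' kernel $\K_f(x;y)$, where $x$ and $y$
have the same length $k$. They are proved in \cite[Sections~2 and~3]{Rains18};
see also \cite[Section~3.2]{ARW}, whose normalisation we follow.

The kernel is meromorphic, equals $1$ for $k=0$, and satisfies
$\K_f(x;y)=\K_f(y;x)$ and $\K_c(x;y)=\De(x;y;c)$. For generic $f,p,q,t$, it has
poles only where one of $fx_i^\pm y_j^\pm$, or one of $c^2x_i^\pm x_j^\pm$ and
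$c^2y_i^\pm y_j^\pm$ with $i\neq j$, lies in $p^{-\mathbb N_0}q^{-\mathbb N_0}$.
If $S=(\sigma_1,\sigma_2)$ and $f^2=t^{k-1}\sigma_1\sigma_2$, then
\begin{equation}\label{princ}
\Gamma(Sx^\pm)=\K_f\big(x;[\sigma_1/f]_k\big)\,P_k(S)\prod_{j=1}^k\Gamma(t^j).
\end{equation}

We also need two cases of Rains' integral formula, stated as
\cite[Theorem~3.1]{ARW}. The first is the braid relation: if
$u_1u_2f^2g^2=pq$, then
\begin{equation}\label{braid}
\int\K_f(x;z)\K_g(z;y)\Dv(z;u_1,u_2)\dd z
=\K_{fg}(x;y)\prod_{r=1}^2\Gamma(fu_rx^\pm,gu_ry^\pm).
\end{equation}
For the second, let $x$ have length $k$, let $v$ and $y$ have length
$\ell\leqslant k$, and put $d:=k-\ell$. If $fg=c$ then, after simplification by
\eqref{tele},
\begin{multline}\label{braid2}
\int\K_f\big(x;v,[b]_d\big)\K_g(v;y)\Dv(v;t^db,t/b)\dd v\\
=G(f)\,\De(x;y;c)\,\Gamma\big(bfx^\pm,\,t^{1-d}fx^\pm/b,\,t^dbgy^\pm,\,tgy^\pm/b\big),
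\end{multline}
where $G(f):=\prod_{j=0}^{d-1}\Gamma(t^{-j}c^2)/\Gamma(t^{-j}f^2)$. Both formulas
hold on the unit torus when $fx^\pm$, $gy^\pm$ and the two parameters of the
density lie in the unit disc.

\subsection{A commutation relation in unequal dimensions}
For $k=\ell$ the next result is \cite[Corollary~3.14]{Rains18}. Our proof adapts
the Bailey lemma argument used there.

\begin{proposition}\label{P_comm}
Let $0<\xi<1$, let $x$ and $w$ have lengths $k\geqslant\ell\geqslant0$, and let
$U$ be a quadruple with
\[
\xi^2t^{k-\ell-1}\,\Pi U=pq.
\]
Put $U':=tc/(\xi U)$, and suppose that $(U,\xi x^\pm,cw^\pm)$ and
$(U',\xi w^\pm,cx^\pm)$ are separated. Then, as meromorphic functions,
\begin{multline}\label{comm}
\int\K_\xi(z;x)\,\Dv(z;U)\,\De(z;w;c)\dd z\\
=P_{k-\ell}(U)\,\Gamma(\xi Ux^\pm,cUw^\pm)
\int\K_\xi(z;w)\,\Dv(z;U')\,\De(z;x;c)\dd z ,
\end{multline}
where the left integral has dimension $k$ and the right has dimension $\ell$.
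\end{proposition}

\begin{proof}
Fix generic arguments for the entries of $U$, $x$ and $w$. Both lists are then
separated for all values of the moduli. The allowed values of these moduli and of
$p,q,t,\xi$ form a convex set in logarithmic coordinates. By
Lemma~\ref{L_contour} it suffices to prove \eqref{comm} on a nonempty open subset
of it. Nongeneric arguments then follow by continuity.

Let $d:=k-\ell$, and define $b,f,g$ by
\[
u_3=bf,\qquad u_4=t^{1-d}f/b,\qquad \xi fg=c.
\]
The balancing condition becomes $u_1u_2=tg^2=pq/(\xi f)^2$, and
\[
U'=(u_1',u_2',u_3',u_4')=\big(fu_2/g,\;fu_1/g,\;tg/b,\;t^dbg\big).
\]
Take $|b|=|x_i|=|w_j|=1$, $|f|<t^d$ and $|u_1|=|u_2|$, and take $p$ so small that
$|g|<1$. Near such a point every integral below may be taken over the unit torus,
so that the order of integration can be changed.

Denote the integrals on the left and right of \eqref{comm} by $L$ and $R$. We
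compute
\[
Z:=\int\K_{\xi f}\big(x;v,[b]_d\big)\K_{\xi g}(v;w)\,
\Dv(v;t^db,t/b,fu_1,fu_2)\dd v
\]
in two ways. By \eqref{braid},
\[
\K_{\xi f}\big(x;v,[b]_d\big)
\prod_{r=1}^2\Gamma\big(\xi u_rx^\pm,fu_rv^\pm,fu_r[b]_d^\pm\big)
=\int\K_\xi(x;z)\K_f\big(z;v,[b]_d\big)\Dv(z;u_1,u_2)\dd z .
\]
Insert this into $Z$, and integrate over $v$ by \eqref{braid2} with
$g\mapsto\xi g$. This gives
\begin{equation}\label{Z1}
Z\prod_{r=1}^2\Gamma\big(\xi u_rx^\pm,fu_r[b]_d^\pm\big)
=G(f)\,\Gamma(\xi u_3'w^\pm,\xi u_4'w^\pm)\,L .
\end{equation}
Since $u_1'u_2'=pq/(\xi g)^2$, the braid relation also gives
\[
\K_{\xi g}(w;v)\prod_{r=1}^2\Gamma\big(\xi u'_rw^\pm,fu_rv^\pm\big)
=\int\K_\xi(w;z)\K_g(z;v)\Dv(z;u'_1,u'_2)\dd z .
\]
Insert this instead, and use \eqref{braid2} with $f\mapsto\xi f$. This gives
\begin{equation}\label{Z2}
Z\,\Gamma(\xi u_1'w^\pm,\xi u_2'w^\pm)
=G(\xi f)\,\Gamma(\xi u_3x^\pm,\xi u_4x^\pm)\,R .
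\end{equation}
Now $1/\Gamma(\xi U'w^\pm)=\Gamma(cUw^\pm)$, and
\[
\frac{G(\xi f)}{G(f)}=\prod_{j=0}^{d-1}\Gamma(t^ju_1u_2,t^ju_3u_4),\qquad
\Gamma\big(fu_r[b]_d^\pm\big)=\prod_{j=0}^{d-1}\Gamma(t^ju_ru_3,t^ju_ru_4).
\]
Eliminating $Z$ from \eqref{Z1} and \eqref{Z2} therefore yields \eqref{comm}.
\end{proof}

For $\xi=c$ both sides factor, and we recover van de Bult's transformation. We
record it together with a vanishing statement.

\begin{corollary}\label{C_vdB}
Let $y$ have length $N\leqslant2k$, and let $U$ be a quadruple with
$\Pi U=t^{2+N-2k}$. Suppose that $(U,cy^\pm)$ and $(t/U,cy^\pm)$ are separated.
Then
\[
\int\Dv(z;U,cy^\pm)\dd z
=P_{2k-N}(U)\,\Gamma(cUy^\pm)\int\Dv(z;t/U,cy^\pm)\dd z ,
\]
where the integrals have dimensions $k$ and $N-k$. If $N<k$ the left side is zero.
\end{corollary}

\begin{proof}
For $N\geqslant k$ this is \cite[Theorem~3.1]{vdB}. Let $d:=k-N>0$. As above we
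may assume that the arguments are generic and that $p$ is small. Put
$b:=ct^{1-d}/u_4$, and replace $y$ by $(y,[b]_d)$ and $u_4$ by $t^du_4$. By
\eqref{tele} and $cb\cdot t^du_4=pq$, the integrand on the left is unchanged. The
new list is separated as soon as $c^2t^{1-d}<1$, so the case $N=k$ applies. Its
right side contains the factor $\Gamma(ct^du_4b)=\Gamma(pq)=0$, and its other
factors are finite.
\end{proof}

\section{Proof and generalisation of the main theorems}\label{S_proofs}

\subsection{Proof of Theorem~\ref{T_weyl}}
Both sides of \eqref{weyl} are real analytic on the connected set of $(p,q,t)$
satisfying \eqref{ass}, so we may assume that $t<q$. Write $T_j'$ for the lists
attached to $(s_i\la,s_ia)$. By Lemma~\ref{L_sep}, one contour encloses all of
the $T_j$, $T_j'$ and $S_j$, and we use it for every variable.

For a variable $w$ at a neighbour $j$ of $i$, put
\[
Y(w):=\begin{cases}
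(q^{-1/2}w,q^{1/2}w)&\text{in type $\B$ if $(i,j)=(n,n-1)$},\\
(t^{-1/2}w,t^{1/2}w)&\text{in type $\CC$ if $(i,j)=(n-1,n)$},\\
(w)&\text{otherwise}.
\end{cases}
\]
This list has length $-\langle\alpha_j,\alpha_i^\vee\rangle$. By \eqref{tele} and
\eqref{quad},
\[
\Gamma(c_{ij}z^\pm w^\pm)=\Gamma_i\big(c_iz^\pm Y(w)^\pm\big).
\]
Similarly $\Gamma_i(S_iz^\pm)=\Gamma_i(c_iz^\pm Y_0^\pm)$, where
$Y_0:=\big(x_it_i^{\,l-(\mu_i-1)/2}\big)_{0\leqslant l<\mu_i}$. Let $y$ be the
concatenation of $Y_0$ and all the $Y(w)$. Its length is
\[
N=2k_i+\langle\la,\alpha_i^\vee\rangle=2k_i-m,
\]
and the contour encloses $c_iy^\pm$. The part of the integrand that depends on
$z^{(i)}$ is $\Dv_i(z^{(i)};T_i,c_iy^\pm)$. By \eqref{bal},
Corollary~\ref{C_vdB} applies with bases $(q_i,t_i)$. It gives zero if $k_i<m$.
Otherwise it replaces $k_i$ by $k_i-m$ and $T_i$ by $t_i/T_i$, and it produces
the factor
\[
P^{(i)}_m(T_i)\,P^{(i)}_{\mu_i}(T_i\,|\,S_i)\prod_wM(w),\qquad
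M(w):=\Gamma_i\big(c_iT_iY(w)^\pm\big).
\]

By \eqref{Ti} and \eqref{Tn} we have, up to order, $T_i'=t_i/T_i$, and $T_j'=T_j$
if $j\neq i$ is not adjacent to $i$. It remains to show that
\begin{equation}\label{neigh}
\Gamma_j(T_jw^\pm)\,M(w)=\Gamma_j(T_j'w^\pm)
\end{equation}
for each variable $w$ at a neighbour $j$.

If $T_i$ is given by \eqref{Ti}, then $h_{i+1}=ch_i$ and $c^2t=pq$ show that
\begin{equation}\label{cT}
cT_i=\Big(t^{1/2}h_{i+1}e_i,\ \frac{pq}{t^{1/2}h_{i+1}e_{i+1}}\Big)
=\Big(\frac{pq\,h_{i-1}e_i}{t^{1/2}},\ \frac{t^{1/2}}{h_{i-1}e_{i+1}}\Big).
\end{equation}
Suppose that $T_j$ is also given by \eqref{Ti}. For $j=i+1$, the first expression
cancels $E_j^+$ and supplies the same pair with $e_i$ in place of $e_{i+1}$. For
$j=i-1$, the second cancels $E_j^-$ and supplies the same pair with $e_{i+1}$ in
place of $e_i$. This proves \eqref{neigh} for such edges. In type $\D$, the edge
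joining $n-2$ and $n$ follows from the symmetry $e_n\mapsto1/e_n$, which
interchanges the vertices $n-1$ and $n$. Only the double edges remain.

Let $(i,j)=(n-1,n)$. In type $\B$ we have
$\Gamma_n(T_nw^\pm)=\Gamma(t^{1/2}h_ne_nw^\pm)$, so the first expression in
\eqref{cT} applies as before. In type $\CC$, the list $T_n$ consists of the two
pairs $t^{\pm1/2}\cdot t^{1/2}h_ne_n$, and $M(w)$ contributes the two lists
$t^{\pm1/2}cT_{n-1}$. The same cancellation occurs twice, between terms with
opposite signs in the exponent.

Let $(i,j)=(n,n-1)$. Then $M(w)$ equals $\Gamma(cT_nw^\pm)$ in type $\B$, by
\eqref{quad}, and $\Gamma(ct^{-1/2}T_nw^\pm)$ in type $\CC$. In both cases the
list contributed is, up to order,
\[
\big(pq/E^-_{n-1},\ t^{1/2}e_n/h_{n-1}\big).
\]
Its effect is to replace $e_n$ by $1/e_n$ in $T_{n-1}$, which proves
\eqref{neigh}. \qed

\subsection{A second elliptic $\A_3$ Selberg integral}
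The integral \eqref{I} is a product of integrals $I_J$, one for each connected
component $J$ of $\{i:k_i>0\}$. The fork $J=\{n-2,n-1,n\}$ of $\D_n$ is a diagram
of type $\A_3$. However, $I_J$ does not have the shape required by
Theorem~\ref{T_ARW}, because both outer vertices are tied to the same pair
$E_{n-2}^-$ at the middle vertex.

\begin{proposition}\label{P_D3}
Let $J=\{n-2,n-1,n\}$ be a component in type $\D_n$. Suppose that
$\mu_{n-2}=\mu_{n-1}=0$ and that $(m,\ell,k):=(k_{n-1},k_{n-2},k_n)$ satisfies
$m\leqslant\ell\leqslant k$. Relabel $e_{n-2},e_{n-1},e_n$ as $e_1,e_2,e_3$, and
put $S:=S_n$, $\delta:=t^{(\mu_n-k)/2}$ and
\[
U_1:=t^{1/2}(e_2,e_3),\qquad U_2:=t^{1/2}(e_1/c,ce_3),\qquad
U_3:=t^{1/2}(e_1,e_2).
\]
Then
\begin{multline}\label{D3}
I_J=P_k(S)\,P_k(U_1\,|\,S)\,P_{k-\ell}(U_1)\,P_{\ell-m}(U_2)\,P_m(U_3)
\prod_{j=1}^k\Gamma(t^j)\\
\times\Sel_{m,\ell}\Big(\frac{\delta t^{1/2}}{ce_3},\,\frac{\delta t^{1/2}}{e_2};\
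\frac{t^{1/2}e_1}{\delta},\,\delta S\Big).
\end{multline}
\end{proposition}

\begin{proof}
By analytic continuation we may assume that $\mu_n>k$ and that the parameters are
generic. Then $c<\delta<1$ by \eqref{ass}, and $\xi:=c/\delta<1$ satisfies
$\xi^2=t^{k-1}\Pi S$. From
\[
\la_{n-2}-\la_{n-1}=k+m-2\ell,\qquad\la_{n-1}-\la_n=\ell-2m,\qquad
\la_{n-1}+\la_n=\mu_n+\ell-2k
\]
we obtain
\begin{equation}\label{three}
\xi^2t^{k-\ell-1}\,\Pi U_1=\xi^2t^{\ell-m-1}\,\Pi U_2=\xi^2t^{m-1}\,\Pi U_3=pq.
\end{equation}

Let $z,w,v$ be the variables at the vertices $n,n-2,n-1$. Their lists are
\[
z:\ (U_1,S),\qquad w:\ t^{1/2}(e_1/c,\,c/e_2),\qquad v:\ t^{1/2}(e_2,\,1/e_3).
\]
Use \eqref{princ} to write $\Gamma(Sz^\pm)$ as
$\K_\xi(z;x)P_k(S)\prod_{j=1}^k\Gamma(t^j)$, where $x:=[\sigma_1/\xi]_k$. We now
apply Proposition~\ref{P_comm} three times. The balancing conditions are
\eqref{three}, and each time $U'=t\delta/U$.

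First transform the integral over $z$. It is replaced by an integral over $\ell$
variables $w'$, coupled to $w$ by $\K_\xi(w';w)$. We have
$\De(w';x;c)=\Gamma(\delta Sw'^{\pm})$ by \eqref{tele}, and
$\Gamma(\xi U_1x^\pm)=P_k(U_1\,|\,S)$. We also pick up $P_{k-\ell}(U_1)$, and $w$
gains the parameters $cU_1$. After cancellation the lists are
\[
w':\ \big(\delta t^{1/2}/e_2,\,\delta t^{1/2}/e_3,\,\delta S\big),\qquad
w:\ U_2,\qquad v:\ t^{1/2}(e_2,\,1/e_3).
\]

Next transform the integral over $w$, whose integrand is
$\K_\xi(w;w')\Dv(w;U_2)\De(w;v;c)$. It is replaced by an integral over $m$
variables $v'$ with couplings $\K_\xi(v';v)\De(v';w';c)$. We pick up
$P_{\ell-m}(U_2)$, while $w'$ gains $\xi U_2$ and $v$ gains $cU_2$. The lists
become
\[
w':\ \big(\delta t^{1/2}/e_2,\,t^{1/2}e_1/\delta,\,\delta S\big),\qquad
v':\ \delta t^{1/2}\big(c/e_1,\,1/(ce_3)\big),\qquad v:\ U_3.
\]

Finally, the integral of $\K_\xi(v;v')\Dv(v;U_3)$ over $v$ equals
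$P_m(U_3)\Gamma(\xi U_3v'^{\pm})$. This changes the list of $v'$ to
$t^{1/2}\big(\delta/(ce_3),\,ce_2/\delta\big)$. What is left is the rank two
integral of Theorem~\ref{T_ARW} in $v'$ and $w'$, with the parameters shown in
\eqref{D3}. The lists of $v'$ and $w'$ have products $t^{2+\ell-2m}$ and
$pq\,t^{2+m-2\ell}$, as \eqref{balA} requires.

To justify each step, concatenate the lists before and after it. Because
$c<\delta<1$, every positive product of two entries is at most $\max(t,\Pi S)<1$.
Hence a single contour serves for all variables on both sides of that step.
\end{proof}

\subsection{Proof of Theorem~\ref{T_main}}
We use the following part of the classification in \cite{BZ}.

\begin{theorem}[Berenstein and Zelevinsky]\label{T_BZ}
Let $\mu$ and $\la=\mu-\sum_ik_i\alpha_i$ be dominant integral weights of a
classical simple Lie algebra of rank $m$. Suppose that all $k_i>0$ and that
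$\dim V_\mu[\la]=1$. Then either the algebra is isomorphic to $\A_m$ and $\mu$ is
a multiple of $\omega_1$ or $\omega_m$, or it is isomorphic to $\B_m$ with
$m\geqslant2$, $\mu$ is a multiple of $\omega_1$ and $k_m=1$.
\end{theorem}

The multiplicities of $V_\mu$ are invariant under $s_i$ for integral $i$. If
$\langle\la,\alpha_i^\vee\rangle<0$ for such an $i$, then Theorem~\ref{T_weyl}
lowers $k_i$. If some $k_i$ becomes negative in this process, then both
$V_\mu[\la]$ and $I_\mu(\la;a)$ vanish. We may therefore assume that all
$k_i\geqslant0$ and that $\langle\la,\alpha_i^\vee\rangle\geqslant0$ for all
integral $i$.

As a graded space, $V_\mu$ is the quotient of $U(\mathfrak n_-)$ by the left
ideal generated by the $f_i^{\mu_i+1}$ with $i$ integral. So if we keep the $k_i$
fixed and replace the remaining $\mu_i$ by large positive integers, the dimension
of the weight space does not change. After this replacement $\la$ is dominant,
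and hence $V_\mu[\la]\neq0$. This proves the first claim.

The same description shows that $V_\mu[\la]$ is the tensor product of the
corresponding weight spaces for the components $J$ of $\{i:k_i>0\}$. Suppose that
it has dimension one. Theorem~\ref{T_BZ}, applied after the replacement, shows
that each $J$ is a path $j_1,\dots,j_m$ with $\mu_{j_r}=0$ for $r<m$. Moreover,
if $J$ contains a double edge, then $j_1$ is its only short root and $k_{j_1}=1$.

We have $k_{j_1}\leqslant\dots\leqslant k_{j_m}$. Indeed, dominance at $j_r$ for
$1<r<m$ says that this sequence is convex. If $m\geqslant2$, then
$k_{j_1}\leqslant k_{j_2}$ follows from dominance at $j_1$ or from $k_{j_1}=1$.
The lists $S_{j_r}$ cancel for $r<m$. At each vertex other than the short end of
a double edge, \eqref{bal} together with $\Pi S_j=pq_jt_j^{-\mu_j}$ is exactly
the corresponding condition in \eqref{balA}, with bases $(q_j,t_j)$. We now go
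through the possibilities for $J$.

\smallskip
\emph{Paths with simple edges.} If $J$ is the fork of $\D_n$, then
Proposition~\ref{P_D3} applies, after the symmetry $e_n\mapsto1/e_n$ if
necessary. For any other $J$ in type $\D$, the same symmetry lets us assume that
$n\notin J$.

Suppose that all $T_j$ with $j\in J$ are given by \eqref{Ti}. Since
$E_i^-=tc/E_{i+1}^+$, Theorem~\ref{T_ARW} gives
\begin{equation}\label{caseA}
I_J=\Sel_{k_{j_1},\dots,k_{j_m}}\big(E^{\epsilon}_{j_1},\dots,E^{\epsilon}_{j_m};\
E^{-\epsilon}_{j_m},S_{j_m}\big),
\end{equation}
where $\epsilon=+$ if $j_1<\dots<j_m$ and $\epsilon=-$ otherwise. The only other
possibility is $J=\{n\}$ in type $\B$ or $\CC$. The rank one case of
Theorem~\ref{T_ARW} then gives
\begin{equation}\label{case1}
I_J=P^{(n)}_{k_n}(T_n,S_n)\prod_{j=1}^{k_n}\Gamma_n(t_n^j).
\end{equation}

\smallskip
\emph{The double edge in type $\B$.} Here $j_r=n+1-r$, and the vertex $n$ carries
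a single variable $z$. We have
$1/\Gamma_{p,q^2}(z^{\pm2})=\Gamma_{p,q^2}(qz^{\pm2})/\Gamma(z^{\pm2})$. So
\eqref{quad} converts the density at this vertex to base $q$:
\[
\Dv_n(z;T_n)=\frac{\Gamma_{p,q^2}(q)}{\Gamma_{p,q^2}(qt)}\,
\Dv\big(z;Q,\,t^{1/2}h_ne_n\big),\qquad Q:=(q^{1/2},-q^{1/2}).
\]
Now $t^{1/2}h_ne_n=tc/E^-_{n-1}$ and $\la_n=k_{n-1}-1$. The four parameters on
the right have product $(-q)(t/q)(-t^{\la_n})=t^{k_{n-1}}$. This is the value
required by \eqref{balA}, thanks to the minus sign in $e_n$. Hence
\begin{equation}\label{caseB}
I_J=\frac{\Gamma_{p,q^2}(q)}{\Gamma_{p,q^2}(qt)}\,
\Sel_{1,k_{j_2},\dots,k_{j_m}}\big(Q,E^-_{j_2},\dots,E^-_{j_m};\
E^+_{j_m},S_{j_m}\big).
\end{equation}

\smallskip
\emph{The double edge in type $\CC$.} Here $(j_1,j_2)=(n-1,n)$ and $k_{n-1}=1$. A
density in one variable depends on the base $t$ only through the factor
$\Gamma(t)$. Up to this factor, we may therefore give both vertices the base
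$t^2$. The edge parameter is $c_n=(pq/t^2)^{1/2}$, and
\[
E^-_{n-1}=c/e_n=t^2c_n/(t^{3/2}e_n),\qquad\Pi T_{n-1}=(t^2)^{k_n}.
\]
Thus Theorem~\ref{T_ARW} applies with $(t,c)$ replaced by $(t^2,c_n)$. Writing
$\Sel^{(n)}$ for the corresponding product, we obtain
\begin{equation}\label{caseC}
I_J=\frac{\Gamma(t)}{\Gamma(t^2)}\,
\Sel^{(n)}_{1,k_n}\big(E^+_{n-1},\,t^{3/2}e_n;\ t^{1/2}e_n,\,S_n\big).
\end{equation}
This exhausts the cases. \qed

\subsection{Additional parameters}
The proof of Theorem~\ref{T_weyl} did not depend on $Y_0$ being a geometric
progression. At each integral vertex $i$ we may therefore replace $S_i$ by
$c_i(y^{(i)})^\pm$, where $y^{(i)}$ is a list of $\mu_i$ generic variables.
Theorem~\ref{T_weyl} then holds with $\Gamma_i\big(c_iT_i(y^{(i)})^\pm\big)$ in
place of $P^{(i)}_{\mu_i}(T_i\,|\,S_i)$. In particular, for dominant integral
$\mu$ and any $\la$ in its Weyl group orbit, the product evaluation persists with
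$\mu_1+\dots+\mu_n$ independent variables in place of $x_1,\dots,x_n$.

\end{document}
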